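# Sharpness of Poisson–Boolean percolation under the minimal moment condition, and the exact criterion for linear growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the phase transition of Poisson–Boolean percolation on $\mathbb R^d$, $d\ge2$, is sharp for every radius law with a finite $d$-th moment, that is, whenever the model is nontrivial. We then determine exactly when the time constant of Boolean first-passage percolation is positive, and exactly when Deijfen's growth model grows linearly. The last two results settle the questions of Gouéré and Marchand about these models.

## 1. Introduction

Throughout, $d\ge2$, $B(z,r)$ is the open Euclidean ball and $B_r=B(0,r)$. Let $\nu$ be a finite nonzero measure on $(0,\infty)$. Under $P_\lambda$, let $\omega$ be a Poisson process on $\mathbb R^d\times(0,\infty)$ with intensity $\lambda\,dz\,\nu(dr)$. We identify $(z,r)$ with $B(z,r)$ and write $\Sigma$ for the union of the balls of $\omega$. We assume
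$$\int r^d\,\nu(dr)<\infty, \tag{1}$$
since otherwise $\Sigma=\mathbb R^d$ almost surely [MR, Proposition 3.1]. Under (1), each bounded set meets finitely many balls.

A *chain* is a finite sequence of balls of $\omega$ in which consecutive balls intersect. For $U,V\subset\mathbb R^d$, write $U\leftrightarrow V$ if $U\cap V\ne\emptyset$, or if some chain has its first ball meeting $U$ and its last ball meeting $V$. Let $\lambda_c$ be the critical intensity for $\Sigma$ to have an unbounded component, and set
$$p_\lambda(R)=P_\lambda(B_R\leftrightarrow\partial B_{2R}),\qquad \hat\lambda_c=\sup\{\lambda:\ p_\lambda(R)\to0\text{ as }R\to\infty\}.$$
Then $0<\hat\lambda_c\le\lambda_c<\infty$ [Go, GT1].

### Sharpness

Renormalization describes the model in detail for $\lambda<\hat\lambda_c$. The transition is called *sharp* if $\hat\lambda_c=\lambda_c$. This was known in the following cases:

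- bounded radii [MR, Zi];
- $d=2$, by Ahlberg, Tassion and Teixeira [ATT];
- $\int r^{5d-3}\nu(dr)<\infty$, by Duminil-Copin, Raoufi and Tassion [DRT];
- the power laws $r^{-d-1-\delta}\mathbf 1_{r\ge1}\,dr$, for $\delta>0$ outside an unspecified countable set, by Dembin and Tassion [DT].

We prove it in general.

**Theorem 1.** *For every $d\ge2$ and every $\nu$ satisfying (1), $\hat\lambda_c=\lambda_c$. More precisely, $p_\lambda(R)\to0$ if $\lambda<\lambda_c$, and $\liminf_{R\to\infty} p_\lambda(R)>0$ if $\lambda\ge\lambda_c$.*

Results known below $\hat\lambda_c$ therefore hold in the whole subcritical phase. For example, by [Go, GT2], the diameter of the component of the origin has a finite $q$-th moment for all $\lambda<\lambda_c$ if $\int r^{d+q}\nu(dr)<\infty$.

### First-passage percolation

Let $T(x,y)$ be the infimum, over polygonal paths from $x$ to $y$, of the length spent outside $\Sigma$. There is a constant $\mu=\mu(\lambda,\nu)$ such that $T(0,x)/|x|\to\mu$ as $|x|\to\infty$, almost surely and in $L^1$ [GT1, Theorem 1].

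Gouéré and Théret [GT1] proved that $\mu>0$ if and only if $\lambda<\hat\lambda_c$, under the extra assumption $\int_0^\infty\nu(r,\infty)^{1/d}dr<\infty$. Gouéré and Marchand [GM, §1.1] asked whether (1) alone gives $\mu>0$ for small $\lambda$. Define
$$I(\nu)=\int_0^\infty\big(r^d\,\nu(r,\infty)\big)^{2/(d+1)}\,\frac{dr}r .$$

**Theorem 2.** *Under (1), $\mu(\lambda,\nu)>0$ if and only if $\lambda<\lambda_c$ and $I(\nu)<\infty$.*

So the answer to their question is no. If $\nu(r,\infty)\asymp r^{-d}(\log r)^{-b}$ with $1<b\le(d+1)/2$, there is a subcritical phase, but $\mu=0$ at every intensity.

### Deijfen's model

Let $\sigma$ be a probability measure on $(0,\infty)$. Take a Poisson process of points $(z,\zeta,r)\in\mathbb R^d\times[0,\infty)\times(0,\infty)$ with intensity $dz\,d\zeta\,\sigma(dr)$. Each point allows a jump from $z$ to any point of $\bar B(z,r)$ in time $\zeta$. Let $T_D(U,x)$ be the infimal time needed to reach $x$ from $U$ by such jumps. This is the growth model of [De].

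The ratio $T_D(\bar B_1,x)/|x|$ converges to a constant $\mu_D$. If $\mu_D>0$, the infected region grows linearly and its asymptotic shape is a ball. Otherwise it grows superlinearly [GM, Theorem 2.5].

Gouéré and Marchand sought a necessary and sufficient condition for $\mu_D>0$. They showed that $\int r^{d+1}\sigma(dr)<\infty$ is necessary and that $\int_0^\infty(\int_x^\infty r\,\sigma(dr))^{1/d}dx<\infty$ is sufficient.

**Theorem 3.** *Deijfen's model grows linearly if and only if*
$$\int_0^\infty r\,\sigma(r,\infty)^{2/(d+1)}\,dr<\infty. \tag{2}$$

The integral $I$ was recently identified by Baslingker, Spivak and Virág [BSV] as the criterion for linear growth of greedy lattice animals and last-passage percolation, following work of Ganguly, Ginsburg and Nam [GGN]. Their upper bound is one ingredient in the sufficiency parts of Theorems 2 and 3. It plays no role in Theorem 1 or in the necessity parts.

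### Method

As explained in [DT], rare large balls obstruct sharp-threshold arguments in $\lambda$. Our proof of Theorem 1 uses no sharp-threshold theorem. It studies the model restricted to radii at most $s$, and the ratio $n$ of its correlation length to $s$.

1. A Menshikov-type inequality for the two-point function turns a small bound into a very small one at a slightly lower intensity (§3).
2. A second-moment argument and a volume-preserving twist of space give a polynomial one-arm bound whose constants do not depend on $\nu$ (§4).
3. Together these reduce $n$ to $n^{1-\beta}$, possibly after increasing $s$, at a summable cost in $\lambda$ (§5).

We end with $n$ bounded and $s$ arbitrarily large. At that point (1) makes the remaining balls negligible. Theorems 2 and 3 are proved in §6.

## 2. Preliminaries

Unless stated otherwise, $c$ and $C$ are positive constants depending only on $d$. Let $P^s_\lambda$ be the law of the balls of radius at most $s$, and put
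$$\tau^s_\lambda(x)=P^s_\lambda\big(B(0,s)\leftrightarrow B(x,s)\big),\qquad \bar\tau^s_\lambda(D)=\sup_{|x|\ge D}\tau^s_\lambda(x).$$
For a measurable family $\mathcal T$ of balls, $U\to\mathcal T$ means that some chain has its first ball meeting $U$ and its last ball belonging to $\mathcal T$.

We use the Harris–FKG inequality and the Mecke formula [LP]. We also use the usual *spatial Markov property*. Let $K$ be the union of a given open set and all balls connected to it, revealed generation by generation. Given this exploration, the balls that miss $K$ form a Poisson process with the original intensity restricted to such balls.

**Lemma 4 (gluing).** *Let $\omega,\omega'$ be independent Poisson processes of balls with intensities $\Lambda$ and $u\Lambda$, where $0<u\le1$. Fix an open set $K$. Let $\omega^K$ consist of the balls of $\omega'$ that meet $K$ and the balls of $\omega$ that miss $K$. If $p=P(K\to\mathcal T\text{ in }\omega)$, then*
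$$P(K\to\mathcal T\text{ in }\omega^K)\ge1-(1-p)^u\ge up .$$

*Proof.* Condition on the balls of $\omega$ that miss $K$. Let $X$ be the $\Lambda$-measure of the balls that meet $K$ and either belong to $\mathcal T$ or can be continued to $\mathcal T$ by a chain of conditioned balls. By considering the last ball of a chain that meets $K$, we get $1-p=Ee^{-X}$. In $\omega^K$ the failure probability is $Ee^{-uX}\le(Ee^{-X})^u$, by Jensen's inequality. ∎

**Lemma 5 (deformation).** *Let $\Phi$ be a volume-preserving, $a$-Lipschitz bijection of $\mathbb R^d$. The map $(z,r)\mapsto(\Phi(z)/a,r)$ sends $P^s_\lambda$ to $P^s_{a^d\lambda}$ and intersecting balls to intersecting balls. In particular, $\tau^s_\lambda(x)\le\tau^s_{a^d\lambda}(x/a)$ for $a\ge1$.*

*Proof.* The map $\Phi/a$ is 1-Lipschitz and pushes $dz$ forward to $a^d\,dz$. ∎

For real $n\ge2$, our induction hypothesis is
$$H(\lambda,s,n):\qquad \bar\tau^s_\lambda(ns)\le n^{-4d}.$$
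It is preserved when $\lambda$ decreases. Put $N=ns$. Let $\mathcal L$ be the event that some chain of balls of radius at most $s$ has its first centre in $B_{nN}$ and its last centre at distance at least $2N$ from the first. Then
$$H(\lambda,s,n)\quad\Longrightarrow\quad P_\lambda(\mathcal L)\le Cn^{-d}. \tag{3}$$
To see this, stop the chain when its displacement first reaches $2N$, and round both end centres to the grid $(s/\sqrt d)\mathbb Z^d$. There are at most $Cn^{2d}\cdot n^d$ possible pairs of grid points, and the two points of each pair are at distance at least $N$. A union bound gives (3).

## 3. A Menshikov inequality for the two-point function

We cut a connection at its pivotal balls, as in Menshikov's argument [Me]. A long gap between pivotal balls forces a second path between two specified balls. Its cost is therefore a two-point probability rather than a one-arm probability.

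**Proposition 6.** *If $J\ge4$ and $\bar\tau^s_\lambda(D)\le J^{-2}$, then for all $u>0$,*
$$\bar\tau^s_{e^{-u}\lambda}(JD)\le e^{-uJ/8}.$$

*Proof.* The hypothesis forces $D\ge2s$. Fix $x$ with $|x|\ge JD$.

*Discretization.* Partition $[-m,m)^d\times(0,s]$ into finitely many cells of diameter at most $1/m$ and of $\lambda\,dz\,\nu(dr)$-measure at most 1. Pick $(z,r)$ in each cell and represent the cell by $B(z,r-2/m)$, discarding it if $r\le2/m$. The representative is contained in every ball of the cell. Call a cell *open* if it contains a point of $\omega$.

Add two terminals $o=B(0,s)$ and $o'=B(x,s)$, which are always open. Join two vertices when their balls intersect. This is independent site percolation on a finite graph. Let $A$ be the event that an open path joins $o$ to $o'$.

Open paths give chains of $\omega$. Conversely, since balls are open sets, every chain gives an open path when $m$ is large. By Fatou's lemma it suffices to show $P_{e^{-u}\lambda}(A)\le e^{-uJ/8}$.

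*Counting pivotal vertices.* Work at an intensity $t\le\lambda$. On $A$, list the terminals and the open pivotal vertices in the order in which every self-avoiding open path from $o$ to $o'$ visits them:
$$o=b_0,b_1,\dots,b_k=o'.$$
Let $F(i,b,b')$ be the event that $A$ occurs, $b_i=b$, and $b'=b_j$ for some $j>i$. Let $G(b,b')$ be the event that $b$ and $b'$ are joined by a path whose interior vertices are open and nonterminal. If the centres of $b,b'$ are at distance at least $D$, then $P_t(G(b,b'))\le J^{-2}$.

Suppose $A$ occurs and $k\le J$. For some $i\le J-1$, the centres of $b=b_i$ and $b'=b_{i+1}$ are at distance at least $D$. These two vertices are not adjacent. No single vertex separates them in the open subgraph, since it would be a pivotal vertex between them. By Menger's theorem they are joined by two internally disjoint open paths $\gamma_1,\gamma_2$.

Each interior vertex of $\gamma_2$ is connected to $o'$ without using $b$. It therefore lies on no self-avoiding open path from $o$ to $b$. Likewise, it lies on no such path from $b'$ to $o'$.

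Now close any set of interior vertices of $\gamma_2$. The event $A$ persists, thanks to $\gamma_1$. The vertices $b,b'$ remain in the list, and the part of the list up to $b$ is unchanged. Thus the states outside the interior of $\gamma_2$ certify $F(i,b,b')$, while the states in it certify $G(b,b')$.

Reimer's inequality [Re] states that, under a product measure on a finite cube, the probability that two arbitrary events are certified by disjoint sets of coordinates is at most the product of their probabilities. For each $i$ we have $\sum_{b,b'}\mathbf 1_{F(i,b,b')}\le k\mathbf 1_A$. Hence
$$P_t(A,\ k\le J)\le J^{-2}\sum_{0\le i\le J-1}\ \sum_{b,b'}P_t(F(i,b,b'))\le J^{-1}E_t[k;A].$$
Also $P_t(A,\ k>J)\le J^{-1}E_t[k;A]$. So $E_t[k;A]\ge\frac J2P_t(A)$.

Let $\Lambda_b$ be the $dz\,\nu(dr)$-measure of the cell $b$. Since $t\Lambda_b\le1$, Russo's formula gives
$$t\frac d{dt}P_t(A)=\sum_b\frac{t\Lambda_b}{e^{t\Lambda_b}-1}P_t(b\text{ is open and pivotal})\ge\frac12E_t[k-1;A]\ge\frac J8P_t(A).$$
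Integrate over $t\in[e^{-u}\lambda,\lambda]$. ∎

**Corollary 7.** *If $\lambda<\lambda_c$ and $s>0$, then $H(\lambda,s,n)$ holds for arbitrarily large $n$.*

*Proof.* Fix $\lambda'\in(\lambda,\lambda_c)$. Set $J_i=J_0^{2^i}$ and $u_i=J_i^{-1/2}$. Take $J_0\ge4$ so large that $e^{-\sum u_i}\lambda'\ge\lambda$ and $e^{-\sqrt J/8}\le J^{-12d}$ for all $J\ge J_0$.

All components are bounded at intensity $\lambda'$, so $\bar\tau^s_{\lambda'}(D_0)\le J_0^{-2}$ for some $D_0$. Put $D_{i+1}=J_iD_i$. Iterating Proposition 6 gives $\bar\tau^s_\lambda(D_i)\le J_i^{-6d}$ for $i\ge1$. Since $D_i\le D_0J_i$, we may take $n=D_i/s$ for any large $i$. ∎

## 4. A uniform one-arm bound

**Proposition 8.** *For $\varepsilon\in(0,1)$ there are $\gamma\in(0,1/4)$ and $C_1$, depending only on $d$ and $\varepsilon$, with the following property. Suppose that $e^\varepsilon\lambda<\lambda_c$ and $H(\lambda,s,n)$ holds, and let $N=ns$. Then for every integer $1\le L\le n$,*
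$$P^N_\lambda\big(B(0,s)\to\{(z,r):|z|\ge LN\}\big)\le C_1L^{-\gamma}.$$

*Proof.* We show that slower decay produces percolation at intensity $e^\varepsilon\lambda$. The last step is a dynamic renormalization in the style of Grimmett and Marstrand [GrM]. The use of large balls as seeds comes from [DT].

Take $N$ as the unit of length. All radii are then at most 1, and consecutive centres in a chain are at distance less than 2. Call a ball a *seed* if its radius exceeds $s$.

**Constants.** Put $a=e^{\varepsilon/(2d)}<1.3$ and $u=\varepsilon/200$. Choose $Q\ge1000$ with $1+\pi/\log(Q/8)\le a$. Let $M$ be the size of a $1/(4Q)$-net of the sphere of radius $1/2$. Choose $\delta>0$ such that $\delta_1=2\delta^{1/M}$ satisfies $2\delta_1^u\le1/4$. Choose $\gamma\in(0,1/4)$ with
$$\frac{(200Q)^{2\gamma}}{(1-\gamma)(1-2\gamma)}\le1+\frac\delta2 .$$
Finally, $C_1\ge1$ will be large in terms of these constants.

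Let $A_x(t)$ be the event $B(x,s)\to\{(z,r):|z-x|\ge t\}$, and let $\theta(t)$ be its probability under $P^1_\lambda$. For $t\ge1$, this event depends only on balls centred in $B(x,3t)$.

Suppose the conclusion fails. Let $R$ maximize $t^\gamma\theta(t)$ over the integers $1\le t\le n$. Then $R^\gamma\theta(R)>C_1$, so
$$n\ge R\ge C_1,\qquad\theta(R)\ge R^{-\gamma},\qquad\theta(t)\le(R/t)^\gamma\,\theta(R)\quad(t=1,\dots,R). \tag{4}$$

Put $\ell=R/Q$ and $m=\lfloor\ell/100\rfloor$, so that $R/m\le200Q$. A *comb at $y$* is a set $S=\{x_1,\dots,x_m\}\subset B(y,\ell)$ with $|x_i-x_j|\ge6|i-j|$ for all $i,j$. For a finite set $S$, write $S^+=\bigcup_{x\in S}B(x,s)$. Define the shells
$$\Gamma_j(y)=\{z:\ \ell/2+12j\le|z-y|\le\ell/2+12j+6\},\qquad0\le j<2m .$$
Choosing one point from each of $m$ distinct shells gives a comb at $y$.

**Step 1: a comb connects far with high probability.** Let $S$ be a comb at 0, and let $X=\sum_i\mathbf 1_{A_{ax_i}(R)}$. For $i\ne j$, the events $A_{ax_i}(|i-j|)$ and $A_{ax_j}(|i-j|)$ are independent. Hence
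$$P\big(A_{ax_i}(R)\cap A_{ax_j}(R)\big)\le\theta(|i-j|)^2.$$
By (4),
$$\frac{EX^2}{(EX)^2}\le\frac{R^\gamma}m+\frac1{m^2}\sum_{i\ne j}\Big(\frac R{|i-j|}\Big)^{2\gamma}\le\frac{R^\gamma}m+\Big(\frac Rm\Big)^{2\gamma}\int_0^12(1-t)\,t^{-2\gamma}\,dt .$$
The integral equals $1/((1-\gamma)(1-2\gamma))$. For large $C_1$ the right side is at most $1+\delta$, so $P(X>0)\ge1-\delta$.

**Step 2: it finds seeds in some direction.** Let $Y$ be an $\ell/4$-net of $\partial B_{R/2}$ of size $M$. Let $E_y$ be the event that a chain with all centres in $B_R$ joins $(aS)^+$ to a ball centred in $B(ay,a\ell/2)$.

If $X>0$, stop a corresponding chain at its first centre of norm at least $aR/2$. This shows that $E_y$ occurs for some $y\in Y$. By Harris–FKG, $\prod_{y\in Y}P(E_y^c)\le\delta$. So some $y\in Y$ has $P(E_y^c)\le\delta^{1/M}$.

A chain realizing $E_y$ crosses every dilated shell $a\Gamma_j(y)$. Each has width at least 6. The chain therefore has a subchain with all centres in that shell and end centres at distance at least 2. Outside $\mathcal L$, this subchain contains a seed. By (3) and (4), $P(\mathcal L)\le\delta^{1/M}$ for large $C_1$.

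Thus, for each $j$, with probability at least $1-\delta_1$ a chain with centres in $B_R$ joins $(aS)^+$ to a seed centred in $a\Gamma_j(y)$.

**Step 3: it finds seeds in any prescribed direction.** A comb need not be symmetric, so we rotate the target while keeping the comb fixed. Let $|y'|=R/2$. Let $O_\phi$ be the rotation by angle $\phi$ in a plane through $0,y,y'$, and choose $|\phi_0|\le\pi$ with $O_{\phi_0}y=y'$.

Let $\phi(t)$ equal 0 for $t\le2\ell$, equal $\phi_0$ for $t\ge R/4$, and be affine in $\log t$ in between. Define
$$\Phi(z)=O_{\phi(|z|)}\,z .$$
This map rotates each sphere about 0, so it preserves volume. Its Lipschitz constant is at most
$$1+\sup_t t|\phi'(t)|\le1+\pi/\log(Q/8)\le a.$$
The map $\Phi/a$ sends $aS$ to $S$, sends $a\Gamma_j(y)$ to $\Gamma_j(y')$, and sends $B_R$ into itself.

Put $\lambda_1=a^d\lambda=e^{\varepsilon/2}\lambda$. By Lemma 5 and translation invariance, for every comb $S$ at any point $x$, every $y$ with $|y-x|=R/2$, and every $j$,
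$$P^1_{\lambda_1}\big(S^+\to\{\text{seeds centred in }\Gamma_j(y)\}\text{ using balls centred in }B(x,R)\big)\ge1-\delta_1. \tag{5}$$

**Step 4: percolation.** Consider the square lattice $\frac R2\mathbb Z^2\times\{0\}^{d-2}$. Let $\omega$ have law $P^1_{\lambda_1}$. For each oriented edge $(x,y)$, let $\omega_{xy}$ be an independent process with law $P^1_{u\lambda_1}$, restricted to centres in $B(x,R)$. Each point lies in at most 100 of these regions. The union of all the processes is therefore dominated by $P_{e^\varepsilon\lambda}$.

We grow an open set $K$ and a set of *active* vertices. Each active vertex $x$ carries a comb $S_x$ at $x$ with $S_x^+\subset K$. Initially only 0 is active, $S_0$ is any comb at 0, and $K$ is the union of $S_0^+$ and the balls of $\omega$ connected to it.

While there is an untested edge from an active vertex $x$ to an inactive vertex $y$, test the first such edge in a fixed order, as follows.

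- Add to $K$ the balls of $\omega_{xy}$ that meet $K$. Then add all balls of $\omega$ connected to the enlarged set.
- The test succeeds if at least $m$ of the shells $\Gamma_j(y)$ contain the centre of a seed added so far. In that case these centres provide a comb $S_y$, and $y$ becomes active.

Given the past, $\omega_{xy}$ is unexamined, and the balls of $\omega$ that miss $K$ are Poisson. Apply Lemma 4 with the intensity restricted to balls centred in $B(x,R)$. By (5), each shell fails with conditional probability at most $\delta_1^u$. By Markov's inequality, the test fails with conditional probability at most $2\delta_1^u\le1/4$.

The active set thus dominates the cluster of the origin in bond percolation on $\mathbb Z^2$ with parameter $3/4$. So $K$ grows without bound with positive probability. Only finitely many balls meet $S_0^+$, so the union of the processes then has an unbounded component. This contradicts $e^\varepsilon\lambda<\lambda_c$. ∎

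## 5. Proof of Theorem 1

**Proposition 9.** *For $\varepsilon\in(0,1)$ there are $\beta\in(0,1/4)$ and $n_0$, depending only on $d$ and $\varepsilon$, with the following property. Suppose that $e^\varepsilon\lambda<\lambda_c$, that $n\ge n_0$, and that $H(\lambda,s,n)$ holds. Put $u=n^{-\beta/2}$. Then $H(e^{-3u}\lambda,s',n^{1-\beta})$ holds for $s'=s$ or for $s'=ns$.*

*Proof.* Take $\gamma$ from Proposition 8, and put
$$\beta=\frac\gamma{4d+12},\qquad J=n^\beta,\qquad N=ns,\qquad L=\lfloor\sqrt n\rfloor,\qquad\lambda_i=e^{-iu}\lambda .$$
In this proof $C'$ denotes constants depending on $d$ and $\varepsilon$, and $n$ is large. In particular $e^{-uJ/8}\le n^{-4d}$. Let
$$U=\{z:|z|>2LN\},\qquad q=P^N_{\lambda_1}(B_N\leftrightarrow U),\qquad W=\int_{B_N}\tau^s_{\lambda_1}(x)\,dx .$$
We first show that $q$ and $W$ cannot both be large:
$$u\,W\,(q-Cn^{-d})\le C'N^dn^{-\gamma/2}. \tag{6}$$

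Let $\omega$ and $\omega'$ be independent, with laws $P^N_{\lambda_1}$ and $P^N_{u\lambda_1}$. Their union is dominated by $P^N_\lambda$. Let $K$ be the union of $U$ and the balls of $\omega$ connected to it.

On $\{B_N\leftrightarrow U\}\setminus\mathcal L$, follow a chain from $B_N$ to $U$ until its displacement first reaches $2N$. This initial part contains a ball of radius greater than $s$ centred in $B_{6N}$. By (3), with probability at least $q-Cn^{-d}$, the exploration therefore reveals a point $z\in B_{6N}$ with $B(z,s)\subset K$.

Condition on such an exploration. For every $x$, the probability that $B(x,s)\leftrightarrow U$ in $\omega\cup\omega'$ is at least $u\,\tau^s_{\lambda_1}(x-z)$. This is trivial if $B(x,s)$ meets $K$. Otherwise it follows from the Markov property and Lemma 4, with $\mathcal T$ the family of balls meeting $B(x,s)$. Integrating over $x$ gives
$$uW(q-Cn^{-d})\le\int_{B_{7N}}P^N_\lambda\big(B(x,s)\leftrightarrow U\big)\,dx .$$
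A chain realizing the event on the right has a centre at distance at least $LN$ from $x$. Proposition 8 bounds the integrand by $C_1L^{-\gamma}$, which proves (6).

*Case 1: $q\le J^{-2}$.* Then $\bar\tau^N_{\lambda_1}(3LN)\le J^{-2}$. Proposition 6 gives $\bar\tau^N_{\lambda_2}(3JLN)\le n^{-4d}$. Since $3JL\le n^{1-\beta}$, the conclusion holds with $s'=N$.

*Case 2: $q>J^{-2}$.* Then (6) gives $W\le C'u^{-1}J^2N^dn^{-\gamma/2}$. Put $D=N/J^2$, and let $D\le|x|\le N$. By Lemma 5, isotropy and monotonicity in the intensity,
$$\tau^s_{\lambda_2}(x)\le\tau^s_{\lambda_1}(y)\qquad\text{whenever }e^{-u/d}|x|\le|y|\le|x| .$$
These $y$ fill a volume at least $cuD^d$. Hence
$$\tau^s_{\lambda_2}(x)\le\frac W{cuD^d}\le C'n^{(2d+3)\beta-\gamma/2}=C'n^{-3\beta}\le J^{-2}.$$
For $|x|\ge N$ the same bound follows from $H(\lambda,s,n)$. So $\bar\tau^s_{\lambda_2}(D)\le J^{-2}$, and Proposition 6 gives $\bar\tau^s_{\lambda_3}(N/J)\le n^{-4d}$. Since $N/J=n^{1-\beta}s$, the conclusion holds with $s'=s$. ∎

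**Proof of Theorem 1.** Let $\lambda<\lambda_c$, and choose $\varepsilon\in(0,1)$ with $e^{2\varepsilon}\lambda<\lambda_c$. Fix $s_0>0$ and a large $n_*\ge n_0$. By Corollary 7, $H(e^\varepsilon\lambda,s_0,n)$ holds for some $n>n_*$.

Apply Proposition 9 repeatedly, as long as the current value of $n$ exceeds $n_*$. Reading the steps backwards, the total decrease in the logarithm of the intensity is at most
$$3\sum_{i\ge0}n_*^{-\frac\beta2(1-\beta)^{-i}},$$
which is less than $\varepsilon$ for large $n_*$. We obtain $H(\lambda,s,n)$ for some $s\ge s_0$ and some $n\in[\sqrt{n_*},n_*]$.

Put $R=4ns$. If $B_R\leftrightarrow\partial B_{2R}$, then either $\mathcal L$ occurs or a ball of radius greater than $s$ meets $\bar B_{2R}$. Therefore
$$p_\lambda(R)\le Cn_*^{-d/2}+C\lambda\,n_*^d\int_{r>s_0}r^d\,\nu(dr).$$
Take $n_*$ large and then $s_0$ large. By (1), $\liminf_{R\to\infty}p_\lambda(R)=0$.

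We finish with Gouéré's renormalization [Go], which we recall. For all $\lambda$ and $R$,
$$p_\lambda(10R)\le C_2\,p_\lambda(R)^2+C_2\lambda\int_{r>R}r^d\,\nu(dr), \tag{7}$$
where $C_2=C_2(d)$. The second term bounds the probability that a ball of radius greater than $R$ meets $\bar B_{20R}$. If there is no such ball, a crossing at scale $10R$ gives two crossings at scale $R$ by balls of radius at most $R$. They are centred at points of fixed nets of $\partial B_{10R}$ and $\partial B_{20R}$, of bounded size, and for each pair of net points they are independent. This proves (7).

Suppose $\liminf_{R\to\infty} p_\lambda(R)=0$. Then some $R_0$ satisfies
$$C_2\,p_\lambda(R_0)<\tfrac12,\qquad C_2^2\lambda\int_{r>R_0}r^d\,\nu(dr)<\tfrac14 .$$
By (7), $p_\lambda(10^kR_0)\to0$. A covering argument gives $p_\lambda(R')\le Cp_\lambda(R)$ for $3R\le R'\le30R$, so $p_\lambda(R)\to0$. The two strict inequalities persist at nearby intensities.

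Hence $\{\lambda>0:\liminf p_\lambda(R)=0\}$ is open and equals $\{\lambda>0:p_\lambda(R)\to0\}$. We have shown that it contains $(0,\lambda_c)$. It contains no $\lambda>\lambda_c$, so it equals $(0,\lambda_c)$. ∎

## 6. Linear growth

A ball has *level $k$* if its radius lies in $[2^k,2^{k+1})$. Put
$$\rho_k=\nu[2^k,2^{k+1}),\qquad g_k=(2^{kd}\rho_k)^{2/(d+1)}.$$
Since $t\mapsto t^{2/(d+1)}$ is subadditive, $I(\nu)<\infty$ if and only if $\sum_{k\ge0}g_k<\infty$. In the same way, (2) is equivalent to $\sum_{k\ge0}g_k<\infty$ for the measure $\nu(dr)=r\,\sigma(dr)$.

### 6.1 Necessity in Theorems 2 and 3

If $B_R\leftrightarrow\partial B_{2R}$, then $\inf_{|x|=2R}T(0,x)\le\sup_{|x|\le R}T(0,x)$. When $\mu>0$, this fails almost surely for large $R$. So $\mu>0$ implies $p_\lambda(R)\to0$, and hence $\lambda<\lambda_c$ by Theorem 1.

We treat the two integral conditions together. In the Boolean model put $t=T$. In Deijfen's model write $\mu$ for $\mu_D$, and put
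$$t(x,y)=\sup_{y'\in\bar B(y,1)}T_D(\bar B(x,1),y').$$
In both cases $t$ satisfies the triangle inequality, its law is isometry invariant, $Et(0,x)=O(1+|x|)$, and $Et(0,x)/|x|\to\mu$. For Deijfen's model these facts hold for every $\sigma$ [GM, Appendix B]. By subadditivity, $Et(0,x)\ge\mu|x|$.

Suppose that $\mu>0$ and that the relevant integral diverges. For $k\ge1$, define a *shortcut of level $k$* to be:

- in the Boolean model, any ball of level $k$;
- in Deijfen's model, a point $(z,\zeta,r)$ with $2^k\le r<2^{k+1}$ and $\zeta\le\mu2^k/8$.

Put $w_k=2^{k-1}$. A level-$k$ shortcut centred at $z$ gives
$$t(z,y)\le\mu w_k/4\qquad\text{for }|y-z|\le w_k .$$
The centres of the shortcuts form independent Poisson processes, with intensities $\eta_k$ say. The numbers $h_k=(\eta_kw_k^d)^{2/(d+1)}$ have infinite sum. By thinning, we may assume $h_k\le1/10$ while keeping the sum infinite. Discard levels with $h_k=0$, and set $\ell_k=w_k/h_k$. Then
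$$\ell_k\ge10w_k,\qquad\eta_k\,\ell_k\,(w_k\ell_k)^{(d-1)/2}=1. \tag{8}$$

For each $j$, finitely many levels have $\ell_k\in[2^j,2^{j+1})$. The sum of their $h_k$ is at most four times the term with the largest $k$. Keep only that level, and then keep only a suitable residue class of $j$ modulo 3. This gives distinct levels $k_1,k_2,\dots$ with
$$\ell_{k_{i+1}}\ge4\ell_{k_i},\qquad\sum_ih_{k_i}=\infty.$$

Let $t_i\ge t$ be the passage time that uses only the shortcuts of levels $k_1,\dots,k_i$. In Deijfen's model we also keep all points of radius less than a fixed $r_*$ with $\sigma(0,r_*)>0$, and we discard the finitely many selected levels with $2^{k}<r_*$. Then
$$f_i=\sup_{|x|\ge\ell_{k_i}}\frac{Et_i(0,x)}{|x|}\in[\mu,\infty).$$
We claim that $f_i\le(1-ch_{k_i})f_{i-1}$. This gives $f_i\to0$, a contradiction.

Write $w=w_{k_i}$ and $\ell=\ell_{k_i}$. By subdivision and isotropy, it suffices to consider $x=De_1$ with $\ell\le D\le2\ell$. By (8), with probability at least $c$ there is a level-$k_i$ shortcut centred at a point $z=(z_1,z_\perp)$ with
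$$0.3D\le z_1\le0.6D,\qquad|z_\perp|\le\tfrac14\sqrt{w\ell}.$$
If so, travel from 0 to $z$, then to $z+we_1$, then to $x$.

The first and last legs each advance at least $\ell/4\ge\ell_{k_{i-1}}$ in direction $e_1$. Their total length is at most
$$D-w+2\cdot\frac{|z_\perp|^2}{\ell/2}\le D-\frac{3w}4.$$
The level-$k_i$ shortcuts are independent of $t_{i-1}$. So the conditional expected time is at most
$$f_{i-1}(D-3w/4)+\mu w/4\le f_{i-1}(D-w/2).$$
If there is no such shortcut, it is at most $f_{i-1}D$. Since $w/D\ge h_{k_i}/2$, the claim follows. ∎

### 6.2 The greedy bound

By (1), the largest radius of a ball meeting $B_{2R}$ is $o(R)$ in probability.

The next lemma is a form of the continuous greedy path bound of [BSV]. That paper writes the proof for $d=2$ and indicates the changes for $d\ge3$. We give a proof for all $d$, based on their insertion estimate.

**Lemma 10.** *Suppose $I(\nu)<\infty$, and fix $\lambda,\kappa>0$. For all large $k_0$, the following holds with probability tending to 1 as $R\to\infty$. If a closed polygon of length at most $R$ starts at 0 and passes through the centres of distinct balls of level at least $k_0$, then the radii of these balls sum to at most $\kappa R$.*

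*Proof.* We may restrict to levels $k\le k_1$, where $k_1=k_1(R)$ and $2^{k_1}=o(R)$. Put $h=\kappa/20$ and $\theta_k=h2^{-k}$. For a unit vector $v$ and $0<b\le1$, polar coordinates give
$$\int e^{-(|z|-(1-b)v\cdot z)}dz\le C\int_0^\infty t^{(d-1)/2}e^{-bt/2}\,dt\le Cb^{-(d+1)/2}.$$
Let $b_k=C''g_k$, with $C''=C''(d,\lambda,h)$ large, and take $k_0$ so that $\sum_{k\ge k_0}b_k\le1$. Then for $k\ge k_0$ with $\rho_k>0$,
$$e\lambda\rho_k\int e^{-\theta_k(|z|-(1-b_k)v\cdot z)}dz\le\tfrac12. \tag{9}$$

Insert $m$ centres of level $k$ into an edge of length $D$ and direction $v$. If the new steps are $z_1,\dots,z_{m+1}$, the added length is
$$\Delta=\sum_{i=1}^{m+1}\big(|z_i|-(1-b_k)v\cdot z_i\big)-b_kD .$$
Drop the last summand, which is nonnegative. By the Mecke formula and (9), the expected sum of $e^{m-\theta_k\Delta}$ over all insertions, with $m\ge0$, is at most $2e^{\theta_kb_kD}$. The same formula shows that these bounds multiply over the edges of a polygon.

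For a closed polygon $\Pi$ from 0, let $\Pi_k$ be obtained by deleting the centres of level below $k$. Let $n_k$ be the number of its level-$k$ centres, and let $\Delta_k=|\Pi_k|-|\Pi_{k+1}|\ge0$, where $|\cdot|$ denotes length. Then $\sum_k\Delta_k=|\Pi|$. Put
$$F_j=\sum_{k=j}^{k_1}\Big[\big(1-(k-j)\log2\big)n_k-\theta_k(\Delta_k+b_kR)\Big],$$
which depends only on $\Pi_j$. Let $Z_j$ be the sum of $e^{F_j}$ over polygons of length at most $R$ with levels in $[j,k_1]$.

The polygon $\Pi_{j+1}$ has $1+\sum_{k>j}n_k$ edges. The insertion bound therefore gives $EZ_j\le2EZ_{j+1}$, and so $EZ_j\le2^{k_1-j+1}$.

Every polygon of length at most $R$ satisfies $F_j\le\log(1+Z_j)$ for all $j$. Multiply by $2^j$ and sum over $k_0\le j\le k_1$. All partial sums of $\sum_{i\ge0}2^{-i}(1-i\log2)$ exceed $1/2$, so
$$\frac12\sum_k2^kn_k\le4hR+\sum_j2^j\log(1+Z_j).$$
By Jensen's inequality the last sum has mean $O(2^{k_1})=o(R)$. The total radius is at most $2\sum_k2^kn_k$. Uniformly over polygons, it is thus at most $16hR+o(R)$ in probability. ∎

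### 6.3 Sufficiency in Theorem 2

Let $\lambda<\lambda_c$ and $I(\nu)<\infty$. We follow the coarse-graining strategy of [GT1], with Theorem 1 and Lemma 10 as inputs.

Set $\kappa=1/200$ and $r_0=2^{k_0}$, with $k_0$ large. Call a ball *large* if its radius is at least $r_0$. A *site* is a point $v$ of $V=(r_0/\sqrt d)\mathbb Z^d$.

- The site $v$ is *spoiled* by each large ball that meets $\bar B(v,2r_0)$.
- The site $v$ is *bad* if, after all large balls are deleted, the passage time from $B(v,r_0)$ to $\partial B(v,2r_0)$ is less than $\delta$.

Only finitely many balls meet this annulus, and almost surely there are no tangencies. So zero passage time implies a connection. By Theorem 1, for any $p>0$ we can take $r_0$ large and then $\delta>0$ small so that $P(v\text{ is bad})\le p$. The range of dependence of badness, in lattice units, depends only on $d$.

Let $m=\lceil\kappa R/r_0\rceil$. The number of sequences of $m$ distinct sites that can be visited in order from 0 within length $R$ is at most
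$$e^{R/r_0}\Big(\sum_{v\in V}e^{-|v|/r_0}\Big)^m\le C^m.$$
Each sequence is entirely bad with probability at most $p^{cm}$. Fix $p$ small. With probability tending to 1 as $R\to\infty$, the following three statements hold:

1. every polygon from 0 of length at most $R$ visits at most $\kappa R/r_0$ bad sites;
2. the conclusion of Lemma 10 holds;
3. every ball meeting $B_{2R}$ has radius at most $R/40$.

Assume them, and take any path from 0 stopped on reaching $\partial B_R$. List the lattice cubes, centred at sites, that it visits, and erase loops. This gives distinct sites $v_0=0,v_1,\dots$ with $|v_i-v_{i+1}|\le r_0$. The path meets each $B(v_i,r_0)$, and the last site has norm at least $R-r_0$.

Scan this list. If the current site is unspoiled, record it, with *size* $r_0$, and move to the next site. Otherwise record a large ball that spoils it, with size equal to its radius, and move just past the last site in the list spoiled by that ball. All records are distinct.

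The centre of each record is within three times its size of the first and last sites it accounts for. So the polygon from 0 through any initial sequence of records, ending at the last site accounted for, has length at most 8 times their total size. In particular, the total size of all the records is at least $R/10$.

Stop when the total size first reaches $R/40$. By statement 3 it is then at most $R/20$, so these records lie on a closed polygon from 0 of length at most $R$. By statements 1 and 2, bad sites and balls contribute at most $2\kappa R$ to the total size. At least $R/(100r_0)$ recorded sites are therefore neither bad nor spoiled.

For each such site $v$, the path spends time at least $\delta$ in $\bar B(v,2r_0)$. These balls have bounded overlap, so the path takes time at least $c\delta R/r_0$. Hence $\mu\ge c\delta/r_0>0$. ∎

### 6.4 Sufficiency in Theorem 3

Assume (2), and put $\nu(dr)=r\,\sigma(dr)$. Then $\sum_{k\ge0} g_k<\infty$, so $\nu$ is finite, satisfies (1), and has $I(\nu)<\infty$. Choose $0<\alpha<\lambda_c(\nu)$.

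As in [GM], the points $(z,\zeta,r)$ with $\zeta\le\alpha r$ form a Boolean model with intensity $\alpha\,dz\,\nu(dr)$. Let $T$ be its passage time. A jump from $z$ to $y$ that uses one of these points has $T(z,y)=0$. Any other jump takes time $\zeta>\alpha r\ge\alpha T(z,y)$. Hence
$$T_D(\bar B_1,x)\ge\alpha\,(T(0,x)-1),$$
and Theorem 2 gives $\mu_D\ge\alpha\,\mu(\alpha,\nu)>0$. ∎

## References

[ATT] D. Ahlberg, V. Tassion, A. Teixeira, *Sharpness of the phase transition for continuum percolation in $\mathbb R^2$*, Probab. Theory Related Fields 172 (2018). See also arXiv:1706.03053.

[BSV] J. Baslingker, D. Spivak, B. Virág, *Sharp integral condition for linear growth of greedy lattice animals*, arXiv:2611.24341; and *The shape function of last passage percolation up to constants*, arXiv:2611.24319.

[De] M. Deijfen, *Asymptotic shape in a continuum growth model*, Adv. Appl. Probab. 35 (2003).

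[DRT] H. Duminil-Copin, A. Raoufi, V. Tassion, *Subcritical phase of $d$-dimensional Poisson–Boolean percolation and its vacant set*, Ann. H. Lebesgue 3 (2020), 677–700.

[DT] B. Dembin, V. Tassion, *Almost sharp sharpness for Poisson Boolean percolation*, arXiv:2209.00999.

[GGN] S. Ganguly, V. Ginsburg, K. Nam, *Last passage percolation in hierarchical environments*, arXiv:2411.08018.

[GM] J.-B. Gouéré, R. Marchand, *Continuous first-passage percolation and continuous greedy paths model: linear growth*, Ann. Appl. Probab. 18 (2008); arXiv:0707.1395.

[Go] J.-B. Gouéré, *Subcritical regimes in the Poisson Boolean model of continuum percolation*, Ann. Probab. 36 (2008).

[GrM] G. Grimmett, J. Marstrand, *The supercritical phase of percolation is well behaved*, Proc. Roy. Soc. London A 430 (1990).

[GT1] J.-B. Gouéré, M. Théret, *Positivity of the time constant in a continuous model of first passage percolation*, Electron. J. Probab. 22 (2017); arXiv:1610.05901.

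[GT2] J.-B. Gouéré, M. Théret, *Equivalence of some subcritical properties in continuum percolation*, Bernoulli 25 (2019).

[LP] G. Last, M. Penrose, *Lectures on the Poisson Process*, Cambridge University Press, 2018.

[Me] M. Menshikov, *Coincidence of critical points in percolation problems*, Soviet Math. Dokl. 33 (1986).

[MR] R. Meester, R. Roy, *Continuum Percolation*, Cambridge University Press, 1996.

[Re] D. Reimer, *Proof of the van den Berg–Kesten conjecture*, Combin. Probab. Comput. 9 (2000).

[Zi] S. Ziesche, *Sharpness of the phase transition and lower bounds for the critical intensity in continuum percolation on $\mathbb R^d$*, arXiv:1607.06211.
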